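\documentclass[12pt]{amsart}
\usepackage{latexsym,amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\tr}{{\mathsf T}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cn}{\check n}
\newcommand{\cA}{\check A}

\title{Periodicity of Y-systems and positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A $Y$-system is a rational recursion for finitely many functions of a
discrete time. The first examples arose in Zamolodchikov's work on the
thermodynamic Bethe ansatz \cite{zam}. Further families were attached to
pairs of Dynkin diagrams \cite{rtv}, to quantum affine algebras \cite{kn}
and to continued fractions \cite{tateo}. All of them were conjectured to be
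periodic.

These conjectures were settled one family at a time. Fomin and Zelevinsky
\cite{fzy} treated a single Dynkin diagram, Szenes \cite{szenes} and Volkov
\cite{volkov} the pairs of type $A$, and Keller \cite{keller} all pairs. The
remaining quantum affine cases are due to Inoue, Iyama, Keller, Kuniba and
Nakanishi \cite{iikkn}, and the continued fractions to Nakanishi and Stella
\cite{ns}. Galashin and Pylyavskyy \cite{gp} classified the periodic
bipartite systems. Chin extended their classification to the
skew-symmetrizable case and proved half-periodicity for it
\cite{chin1,chin2}.

Every periodic sequence of mutations in a cluster algebra gives rise to a
system of this kind \cite{nakper}. Mizuno \cite{miz1} described these systems
by pairs of polynomial matrices $A_+(z)$, $A_-(z)$, and showed that
periodicity forces a \emph{simultaneous positivity} of $A_+(1)$ and $A_-(1)$.
In \cite{miz2} he found the periodic systems with two unknown functions. He
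records there that the problem of determining all periodic systems is open,
and expects each of them to carry two reddening sequences.

In this paper we decide periodicity for all the systems considered in
\cite{miz2}, with any number of unknown functions and with a symmetrizer
allowed. Such a system is periodic exactly when $\det A_+$ and $\det A_-$
have no positive zeros (Theorem \ref{thm1}). If the system is invariant under
time reversal, as the families listed above are, we prove more (Theorem
\ref{thm2}). Simultaneous positivity is then sufficient, the two reddening
sequences exist, and the least period is $h_++h_-$ or $2(h_++h_-)$, where
$h_\pm$ are read off from the two determinants. The proofs are uniform and
use no classification. We also show that the converse of Mizuno's theorem is
false in the larger class of \cite{miz1} (Proposition \ref{counter}).

We do not list the matrices that satisfy our criterion. For systems without
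time reversal symmetry, we do not know whether positivity at $z=1$ alone is
sufficient, or whether the reddening sequences always exist.

Several ingredients come from earlier work. Constant solutions greater than
$1$ appear in \cite{gp}, where periodicity is deduced from them through the
classification. Positive fixed points of mutation sequences are studied in
\cite{ishi}, and the Jacobian at such a point in \cite{mizexp}. The reduction
to tropical solutions goes back to \cite{iikkn}, and pairs of reddening
sequences are used to prove periodicity in \cite{miz2,chin2}. The solution of
Section \ref{sec:rev} is modeled on the Perron--Frobenius asymptotics
familiar from the thermodynamic Bethe ansatz. The main new steps are the
estimate of Section \ref{sec:const} and the propagation argument of Section
\ref{sec:trop}.

\section{The general system}

Fix a finite nonempty set $I$, positive integers $p_a$, $d_a$ ($a\in I$), and
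nonnegative integers $n^\pm_{ab;q}$ ($a,b\in I$, $q\in\Z$). We require that
\[
n^\pm_{ab;q}=0\ \text{ unless }0<q<p_a,\qquad n^+_{ab;q}\,n^-_{ab;q}=0,
\]
and that the numbers $\cn^\pm_{ab;q}=d_a^{-1}n^\pm_{ab;q}d_b$ be integers.
Put $D=\diag(d_a)$ and
\[
N_\pm(z)=\Bigl(\sum_q n^\pm_{ab;q}z^q\Bigr)_{a,b\in I},\qquad
A_\pm(z)=\diag(1+z^{p_a})-N_\pm(z),
\]
and write $\cA_\pm=D^{-1}A_\pm D$. Throughout, we assume the
\emph{symplectic property}
\begin{equation}\label{symp}
A_+(z)\,D\,A_-(z^{-1})^\tr=A_-(z)\,D\,A_+(z^{-1})^\tr .
\end{equation}
By \cite{miz1}, this is the condition for the following recursion to come
from a cluster algebra. The \emph{$Y$-system} is
\begin{equation}\label{ysys}
Y_a(u)\,Y_a(u-p_a)=\prod_{b,q}
\frac{(1+Y_b(u-q))^{n^-_{ab;q}}}{(1+1/Y_b(u-q))^{n^+_{ab;q}}},
\qquad a\in I,\ u\in\Z .
\end{equation}

We record four elementary features of \eqref{ysys}.

\smallskip\noindent{\bf Initial values}: The values $Y_a(u)$ with
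$0\le u<p_a$ are free, and all the others are subtraction-free rational
functions of them. We call $\Omega>0$ a \emph{period} if
$Y_a(u+\Omega)=Y_a(u)$ holds identically in the initial values, for all $a$
and $u$. The identity then holds for solutions in any semifield, and for
complex solutions avoiding $0$ and $-1$.

\smallskip\noindent{\bf Inversion}: The substitution $Y\mapsto1/Y$
interchanges $N_+$ and $N_-$.

\smallskip\noindent{\bf Time reversal}: We call the system
\emph{reversible} if $n^\pm_{ab;q}=n^\pm_{ab;p_a-q}$ for all $a,b,q$. In this
case $Y_a(-u)$ is a solution whenever $Y_a(u)$ is.

\smallskip\noindent{\bf Components}: We call the system \emph{connected} if
no partition of $I$ into two nonempty parts makes both $N_+$ and $N_-$ block
diagonal. Every system is a disjoint union of connected ones.

\smallskip
For example, let $G_r$ be the adjacency matrix of the path with $r$ vertices.
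The system of type $A_r\times A_{r'}$ studied in \cite{szenes} has
\begin{equation}\label{typeA}
p_a=2,\quad D=1,\quad N_-=z\,G_r\otimes1,\quad N_+=z\,1\otimes G_{r'}.
\end{equation}
It is reversible and connected.

\section{The formulation of the results}

Inequalities between vectors or matrices are meant entrywise.

\begin{theorem}\label{thm1}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] The $Y$-system \eqref{ysys} is periodic.
\item[(b)] Neither $\det A_+(z)$ nor $\det A_-(z)$ has a positive real zero.
\item[(c)] For every $z>0$ there is a vector $v>0$ with $v^\tr A_+(z)>0$ and
$v^\tr A_-(z)>0$.
\end{enumerate}
When they hold, \eqref{ysys} has a unique constant positive solution
$Y_a(u)=\eta_a$. All zeros of the polynomial
\begin{equation}\label{charpol}
\det\bigl(A_+(z)+A_-(z)\diag(\eta_a)\bigr)
\end{equation}
are then roots of unity, and the least period is the least common multiple of
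their orders.
\end{theorem}

Condition (c) at the single point $z=1$ is Mizuno's \emph{simultaneous
positivity}. In Section \ref{sec:mut} each time step of the system is
realized by mutations. Recall that a sequence of mutations is
\emph{reddening} if its $C$-matrix has no positive entry.

\begin{theorem}\label{thm2}
For a reversible connected system, the following are equivalent: the system
is periodic; it is simultaneously positive; the spectral radii of $N_+(1)$
and $N_-(1)$ are less than $2$. When these hold, put
\[
h_\pm=\pi/\theta_\pm,\qquad
\theta_\pm=\min\{\theta>0;\ \det A_\pm(e^{\ii\theta})=0\}.
\]
\begin{enumerate}
\item[(i)] The numbers $h_\pm$ are integers, and $h_\pm\ge\max p_a$.
\item[(ii)] The forward evolution first becomes reddening after $h_+$ steps,
and the backward evolution after $h_-$ steps.
\item[(iii)] There is a permutation $\omega$ of $I$ with $\omega^2=1$ such
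that every solution satisfies
\[
Y_{\omega(a)}(u+h_++h_-)=Y_a(u).
\]
The least period is $h_++h_-$ if $\omega=1$, and $2(h_++h_-)$ otherwise.
\end{enumerate}
\end{theorem}

For \eqref{typeA} we get $h_-=r+1$ and $h_+=r'+1$. At the end of the paper we
check that $\omega$ reflects both diagrams, so that (iii) contains the
theorem of \cite{szenes}. For an example with unequal $p_a$, system (3) of
\cite[Table 1]{miz2} has $\det A_+=1-z^6+z^{12}$ and
$\det A_-=(1+z^2)(1+z^{10})$. This gives $h_+=18$ and $h_-=10$, the values
found there by direct computation.

The \emph{T-data} of \cite{miz1} are more general than our systems. In them
$\diag(1+z^{p_a})$ is replaced by a matrix
$N_0=(\delta_{ab}+\delta_{a,\sigma(b)}z^{p_a})$, where $\sigma$ is a
permutation of $I$. In that generality positivity does not imply periodicity.

\begin{prop}\label{counter}
There is a T-datum which satisfies condition {\rm(c)} and is not periodic.
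\end{prop}

\begin{proof}
Take $D=1$ and $A_\pm=N_0-N_\pm$, where
\[
N_0=\begin{pmatrix}1&0&z^4\\z&1&0\\0&z&1\end{pmatrix},\quad
N_+=\begin{pmatrix}2z^3&0&2z\\0&0&0\\0&0&0\end{pmatrix},\quad
N_-=\begin{pmatrix}0&2z^2&0\\0&0&0\\0&0&0\end{pmatrix}.
\]
We have $N_+(z)N_-(z^{-1})^\tr=0$, and the only nonzero entry of the matrix
$(N_+-N_-)(z)N_0(z^{-1})^\tr$ is the diagonal entry $2z^3+2z^{-3}$. Hence
\eqref{symp} holds. Condition (c) holds with $v=(1,\lambda,\lambda)$ and
$\lambda$ large. The recursion attached to this datum in \cite{miz1} is
\begin{align*}
T_1(u)\,T_2(u+1)&=T_1(u+3)^2+1,\\
T_2(u)\,T_3(u+1)&=T_1(u+2)^2+1,\\
T_3(u)\,T_1(u+4)&=T_1(u+1)^2+1.
\end{align*}
The first two equations give $T_3(u+2)=T_1(u)$, and the third becomes
$T_1(u)T_1(u+6)=T_1(u+3)^2+1$. For a positive solution the sequence
$\log T_1(3n)$ is therefore strictly convex, and cannot be periodic.
\end{proof}

\section{Mutations}\label{sec:mut}

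\subsection{The seeds}
The realization of \eqref{ysys} by mutations is due to Mizuno \cite{miz1}. We
derive it in the notation needed later. Write $[x]_+=\max(x,0)$. We follow
the conventions of \cite{fz4}: the mutation at $l$ changes the signs in row
and column $l$ of the exchange matrix, and adds
$[b_{jl}]_+[b_{lk}]_+-[-b_{jl}]_+[-b_{lk}]_+$ to every other entry $b_{jk}$.
On the variables it acts by
\begin{gather*}
y_l'=1/y_l,\qquad y_j'=y_j\,y_l^{[b_{lj}]_+}(1+y_l)^{-b_{lj}}\quad(j\ne l),\\
x_lx_l'=\prod_jx_j^{[b_{jl}]_+}+\prod_jx_j^{[-b_{jl}]_+}.
\end{gather*}

The elements of $I\times\Z$ will be called \emph{sites}. The seed at time $t$
is indexed by
\[
R_t=\{(a,u);\ t\le u<t+p_a\}.
\]
For sites $j=(a,u)$ and $l=(c,s)$, put $d_j=d_a$, and let $\alpha^\pm_{jl}$
be the coefficient of $z^{u-s}$ in the entry $(a,c)$ of $A_\pm$. For
$j,k\in R_t$ define
\begin{equation}\label{bdef}
b^t_{jk}=\frac1{d_j}\sum_{l=(c,s),\ s\ge t}
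d_l\bigl(\alpha^+_{jl}\alpha^-_{kl}-\alpha^-_{jl}\alpha^+_{kl}\bigr).
\end{equation}
The matrix $B^t=(b^t_{jk})$ is integral and skew-symmetrizable. For $l=(b,t)$
and $j=(a,t+q)\in R_t$, the definition gives
\begin{equation}\label{bcol}
b^t_{lj}=n^+_{ab;q}-n^-_{ab;q},\qquad b^t_{jl}=\cn^-_{ab;q}-\cn^+_{ab;q}.
\end{equation}
In particular, the mutations at the sites $(b,t)$, $b\in I$, commute.

\begin{prop}
Mutating $B^t$ at all the sites $(b,t)$, and renaming each $(b,t)$ as
$(b,t+p_b)$, produces $B^{t+1}$.
\end{prop}

\begin{proof}
Let $j=(a,t+q)$ and $k=(b,t+q')$ lie in $R_t\cap R_{t+1}$. Then
\[
b^{t+1}_{jk}-b^t_{jk}
=\sum_c\bigl(\cn^-_{ac;q}n^+_{bc;q'}-\cn^+_{ac;q}n^-_{bc;q'}\bigr),
\]
which is the mutation rule, by \eqref{bcol}. Now let $k=(b,t+p_b)$ and
$l=(b,t)$. Property \eqref{symp} says that the sum in \eqref{bdef} vanishes
when it is extended over all sites. For our $k$, the terms with $s<t$ are
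zero. Hence $b^{t+1}_{jk}$ is the negative of the contribution of $s=t$,
namely $-d_j^{-1}d_l(\alpha^+_{jl}-\alpha^-_{jl})$. This equals $-b^t_{jl}$
for $j\in R_t\cap R_{t+1}$, and $0$ for the other $j\in R_{t+1}$.
\end{proof}

Given a family $Y_a(u)$, define for $j=(a,u)\in R_t$
\[
Y^t_j=Y_a(u)\prod_b\prod_{q\le u-t}
\frac{(1+1/Y_b(u-q))^{n^+_{ab;q}}}{(1+Y_b(u-q))^{n^-_{ab;q}}}.
\]
Then $Y^t_{(b,t)}=Y_b(t)$. By \eqref{bcol}, the variables indexed by
$R_t\cap R_{t+1}$ follow the mutation rule. The remaining rule,
$Y^{t+1}_{(b,t+p_b)}=1/Y_b(t)$, is exactly \eqref{ysys}. Thus solutions of
the $Y$-system are the same as sequences of $Y$-seeds $(B^t,Y^t)$ related by
our mutations.

The cluster variables along the same mutations satisfy the
\emph{$T$-system}
\begin{equation}\label{tsys}
T_b(t)\,T_b(t+p_b)=M^+_b(t)+M^-_b(t),\qquad
M^\pm_b(t)=\prod_{a,q}T_a(t+q)^{\cn^\pm_{ab;q}}.
\end{equation}
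The cluster at time $t$ consists of the $T_a(u)$ with $(a,u)\in R_t$.

\subsection{Four facts about cluster algebras}
The following results hold for every skew-symmetrizable exchange matrix.

\smallskip\noindent{\bf Positivity} (\cite{fz1,ls,ghkk}): Every cluster
variable is a Laurent polynomial with nonnegative integer coefficients in the
variables of any cluster.

\smallskip\noindent{\bf Sign-coherence} (\cite{dwz}, \cite[Corollary
5.5]{ghkk}): Each column of a $C$-matrix is either nonnegative or
nonpositive.

\smallskip\noindent{\bf Change of the initial seed} (\cite[Proposition
1.4]{nz}): Mutate the initial seed, with exchange matrix $B$, at $l$. Then
only the row $C_l$ of a given $C$-matrix changes, and it becomes
$-C_l+\sum_j[\varepsilon b_{lj}]_+C_j$ for some sign $\varepsilon$.

\smallskip\noindent{\bf Synchronicity} (\cite[Section 5]{naksync}): Consider
a sequence of mutations followed by a relabeling of the indices. If it
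restores one of the following, then it restores all three: the cluster; the
generic $y$-variables; the $C$-matrix.

\smallskip
By synchronicity, \eqref{ysys} and \eqref{tsys} have the same periods.

\section{The constant solution}\label{sec:const}

In this section we prove Theorem \ref{thm1}.

\subsection{The positivity conditions}
A \emph{$Z$-matrix} is a real square matrix with nonpositive off-diagonal
entries. We use the following consequences of the Perron--Frobenius theorem
\cite[Chapters 2 and 6]{bp}. A $Z$-matrix $A$ has a least real eigenvalue
$\mu(A)$. It depends continuously on $A$, has a nonnegative eigenvector, and
does not exceed any diagonal entry. Moreover, three conditions are
equivalent: $\mu(A)>0$; $A$ is invertible and $A^{-1}\ge0$; $v^\tr A>0$ for
some $v>0$.

For $z\ge0$ the $A_\pm(z)$ are $Z$-matrices, and $A_\pm(0)=1$. Hence (b)
means that $\mu(A_\pm(z))>0$ for all $z>0$. In particular (c) implies (b).
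The converse follows from the next statement.

\begin{prop}\label{common}
Let $z>0$. If $\mu$ is positive on the four matrices $A_\pm(z)$ and
$A_\pm(z^{-1})$, then there is $v>0$ with $v^\tr A_\pm(z)>0$.
\end{prop}

\begin{proof}
Let $W$ be the common value of the two sides of \eqref{symp}. Then
$W^{-1}\ge0$. Let $e$ be the vector with all entries $1$, and put
$v^\tr=e^\tr W^{-1}$. Then $v>0$, and
$v^\tr A_\pm(z)=e^\tr\bigl(A_\mp(z^{-1})^\tr\bigr)^{-1}D^{-1}>0$.
\end{proof}

\begin{prop}
A periodic system satisfies {\rm(b)}.
\end{prop}

\begin{proof}
Suppose that (b) fails. Using inversion, we may assume that
$\mu(A_+(z_0))=0$ for some $z_0>0$. Let $w\ge0$ be a nonzero null vector of
$A_+(z_0)$. In the semifield $(\R,\min,+)$ the $Y$-system reads
\begin{equation}\label{trop}
y_a(u)+y_a(u-p_a)=\sum_{b,q}
\bigl(n^+_{ab;q}[y_b(u-q)]_+-n^-_{ab;q}[-y_b(u-q)]_+\bigr),
\end{equation}
and $y_a(u)=w_az_0^{-u}$ is a solution. Periodicity therefore forces $z_0=1$.

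This case is covered by Mizuno's theorem, but the argument is short. Take a
positive solution of \eqref{tsys}, and let $\bar\xi_a$ be the average of
$\log T_a$ over a period. Since $T_b(t)T_b(t+p_b)>M_b^+(t)$, we have
$\bar\xi^{\,\tr}\cA_+(1)>0$. This contradicts $\cA_+(1)D^{-1}w=0$.
\end{proof}

From now on we assume (c), and it remains to prove periodicity and the last
part of the theorem.

\subsection{The linearization}

\begin{prop}\label{constant}
The $T$-system has a unique constant positive solution $T_a=e^{\xi_a}$, and
all $\xi_a$ are positive. The $Y$-system has a unique constant positive
solution, namely $\eta_b=M_b^-/M_b^+$.
\end{prop}

\begin{proof}
The constant positive solutions of \eqref{tsys} are the fixed points of the
map $\Theta:\R^I\to\R^I$,
\[
\Theta(\xi)_b=\frac12\log\Bigl(\exp\sum_{a,q}\cn^+_{ab;q}\xi_a
+\exp\sum_{a,q}\cn^-_{ab;q}\xi_a\Bigr).
\]
Take $v$ from (c) at $z=1$. Since $(Dv)^\tr\cA_\pm(1)>0$, the map $\Theta$ is
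a contraction for the norm $\max_a|\xi_a|/(d_av_a)$. It sends the nonnegative
orthant into the region $\xi_a\ge\frac12\log2$. This proves the first claim.

In the rest of the proof all matrices are evaluated at $z=1$, and functions
are applied to vectors entrywise. The equations for $\xi$ and for $\eta$ can
be written as
\[
\exp(-\cA_+^\tr\xi)+\exp(-\cA_-^\tr\xi)=1,\qquad
A_+\log(1+1/\eta)=A_-\log(1+\eta).
\]
Our matrices are invertible, and $A_+\cA_-^\tr=A_-\cA_+^\tr$ by \eqref{symp}.
So the pairs $(f,g)$ with $A_+f=A_-g$ are exactly the pairs
$(\cA_-^\tr\xi,\cA_+^\tr\xi)$. Hence the relations
$\log(1+1/\eta)=\cA_-^\tr\xi$ and $\log(1+\eta)=\cA_+^\tr\xi$ give a
bijection between the solutions of the two equations. Under it
$\eta=M^-/M^+$.
\end{proof}

Let $x=(x_j)_{j\in R_0}$ be the initial cluster. For $j=(a,q)\in R_0$ we
write $\xi_j=\xi_a$, and we let $x_j^{(n)}=T_a(q+n)$, regarded as a function
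of $x$. The point $x^*=(e^{\xi_j})$ is fixed by the map $x\mapsto x^{(1)}$.
Let $J$ be the Jacobian matrix of this map at $x^*$, in the coordinates
$\log x_j$.

\begin{prop}\label{jac}
We have $|\det J|=1$. The eigenvalues of $J$ are the zeros of
\eqref{charpol}, and none of them is a positive real number.
\end{prop}

\begin{proof}
In logarithmic coordinates each mutation has Jacobian determinant $-1$, which
gives the first claim. The matrix $J$ represents the time shift on the
solutions of the linearized system
\[
\ell_b(t)+\ell_b(t+p_b)=\sum_{a,q}
\frac{\cn^+_{ab;q}+\eta_b\,\cn^-_{ab;q}}{1+\eta_b}\,\ell_a(t+q).
\]
Its eigenvectors with eigenvalue $z$ are thus the solutions
$\ell_a(t)=w_az^t$. The condition for such a solution is
$w^\tr(\cA_+(z)+\cA_-(z)\diag(\eta_a))=0$, and this gives the second claim.
For $z>0$, the matrix in \eqref{charpol} is a $Z$-matrix, and its product
with the vector $v^\tr$ from (c) is positive. So it is invertible.
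\end{proof}

\subsection{The estimate}
The next statement says that a monomial with a large denominator contributes
little to the value of a cluster variable.

\begin{prop}\label{estimate}
There is $\epsilon>0$ with the following property. If the monomial $x^m$
occurs in the Laurent expansion of a cluster variable $X$, then
\[
\log X(x^*)-m\cdot\xi\ \ge\ \epsilon\,[-m_k]_+\qquad\text{for all }k\in R_0.
\]
\end{prop}

\begin{proof}
By positivity the left side is nonnegative, so we may assume that
$m_k=-s<0$. Let $x_kx_k'=M'+M''$ be the exchange relation of the initial seed
at $k$, and let $L$ be the coefficient of $x_k^{-s}$ in $X$. In the adjacent
cluster, the coefficient of $(x'_k)^s$ in $X$ is $L/(M'+M'')^s$. By
positivity in that cluster, this quotient is a Laurent polynomial with
nonnegative integer coefficients. One of its monomials, say $x^{m'}$,
satisfies
\[
x^m=x_k^{-s}x^{m'}(M')^i(M'')^{s-i}\qquad\text{for some }0\le i\le s.
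\]
Let $\rho_k<1$ be the value of $\max(M',M'')/(M'+M'')$ at $x^*$. At the point
$x^*$ we then have
\[
x^m\le\rho_k^s\,x_k^{-s}x^{m'}(M'+M'')^s\le\rho_k^s\,X.
\]
So we can take $\epsilon=\min_k(-\log\rho_k)$.
\end{proof}

Fix $j\in R_0$ and $n\ge0$, and write $x_j^{(n)}=\sum_mc_mx^m$. Since
$x_j^{(n)}(x^*)=e^{\xi_j}$, the numbers $c_me^{m\cdot\xi-\xi_j}$ form a
probability distribution on the exponents $m$. We denote its expectation by
$\E$, and put $\delta(m)=\xi_j-m\cdot\xi$. Differentiating $\log x_j^{(n)}$
at $x^*$ gives
\begin{equation}\label{mean}
\E\,m_k=(J^n)_{jk},\qquad\text{and so}\qquad
\delta_n:=\E\,\delta=\xi_j-(J^n\xi)_j .
\end{equation}
By Proposition \ref{estimate} we have $\delta\ge0$ on the support of the
distribution, and
\begin{equation}\label{neg}
\E\,[-m_k]_+\le\delta_n/\epsilon .
\end{equation}

\begin{prop}\label{bounded}
The matrices $J^n$, $n\ge0$, are bounded.
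\end{prop}

\begin{proof}
The power series
\[
f(z)=\sum_{n\ge0}\delta_nz^n=\frac{\xi_j}{1-z}-\bigl((1-zJ)^{-1}\xi\bigr)_j
\]
has nonnegative coefficients. By Proposition \ref{jac}, the only pole of this
rational function on the positive axis is a simple pole at $1$. By
Pringsheim's theorem, the series converges for $|z|<1$. There
$|f(z)|\le f(|z|)=O\bigl(1/(1-|z|)\bigr)$, so all poles on the unit circle
are simple. Hence the sequence $\delta_n$ is bounded.

By \eqref{mean} and \eqref{neg}, the entries $(J^n)_{jk}$ are bounded from
below. They also satisfy $\sum_k(J^n)_{jk}\xi_k\le\xi_j$. Since all $\xi_k$
are positive, they are bounded from above as well.
\end{proof}

The inequality $\xi>0$ is essential here. For the product of two $3$-regular
graphs, $T_a=1/2$ is a constant solution, although the system is not
periodic.

\begin{prop}\label{return}
If $J^n$ is sufficiently close to the identity matrix, then $x^{(n)}=x$.
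\end{prop}

\begin{proof}
Fix $j$, and let $J^n$ tend to the identity. Then $\delta_n\to0$. For
$k\ne j$ we have
\[
\E\,|m_k|=(J^n)_{jk}+2\,\E\,[-m_k]_+\longrightarrow0.
\]
The $m_k$ are integers and $\delta$ is nonnegative. So, by Markov's
inequality, the following holds with probability close to $1$: $m_k=0$ for
all $k\ne j$, and $0\le\delta(m)<\xi_j$. For such $m$ we have
$\delta(m)=(1-m_j)\xi_j$, and therefore $m_j=1$.

Thus the monomial $x_j$ occurs in $x_j^{(n)}$, with a coefficient which is at
least $1$. But $x_j^{(n)}$ and $x_j$ take the same value at $x^*$. By
positivity, they are equal.
\end{proof}

The powers of $J$ are bounded and $|\det J|=1$. Hence $J$ is diagonalizable,
with eigenvalues on the unit circle, and some of its positive powers are
arbitrarily close to the identity. By Proposition \ref{return}, the system is
periodic. The same proposition shows that $n$ is a period if $J^n=1$, and the
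converse is clear. So the least period is the order of $J$. In view of
Proposition \ref{jac}, this proves Theorem \ref{thm1}. \qed

\section{Tropical solutions and permutations}\label{sec:trop}

\subsection{The cones}
In the rest of the paper a \emph{solution} means a real solution of
\eqref{trop}, unless stated otherwise. A solution $y$ is determined by its
$Y$-seed $y^t\in\R^{R_t}$ at any time $t$, and this vector can be prescribed
freely. We have $y^t_{(b,t)}=y_b(t)$, and the mutations take the form
\begin{equation}\label{tropmut}
\begin{split}
y^{t+1}_{(a,t+q)}&=y^t_{(a,t+q)}
+\sum_b\bigl(n^+_{ab;q}[y_b(t)]_+-n^-_{ab;q}[-y_b(t)]_+\bigr),\\
y^{t+1}_{(a,t+p_a)}&=-y_a(t),
\end{split}
\end{equation}
where $0<q<p_a$.

Let $O_t^\pm$ be the \emph{cone} of solutions with $\pm y^t\ge0$. For
$j\in R_t$, let $e_j^\pm$ be the solution for which $\pm y^t$ is the $j$th
unit vector. By \eqref{tropmut}, it does not depend on the choice of $t$ with
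$j\in R_t$. The $C$-matrix leading from time $t$ to time $s$ has the rows
$(e_j^+)^s$, $j\in R_t$. Sign-coherence, applied to $B^t$ and to $-B^t$, can
be stated as follows.

\smallskip\noindent{\bf (S)} On each cone $O_t^\pm$, every coordinate $y^s_k$
is an integral linear function of $y^t$ which does not change sign.

\smallskip
In particular, nonnegative linear combinations of elements of one cone are
well defined, and can be computed at any time. The mutations from time $0$ to
time $s$ are reddening exactly when $O_0^+\subset O_s^-$.

By \eqref{bcol}, the rule for changing the initial seed, applied to $B^t$ and
to $-B^t$, gives the following.

\smallskip\noindent{\bf (E)} For all $b$, $t$, $s$ and each sign $\sigma$,
there is a sign $\varepsilon$ such that
\[
(e^\sigma_{(b,t)})^s+(e^\sigma_{(b,t+p_b)})^s
=\Bigl(\sum_{a,q}n^\varepsilon_{ab;q}\,e^\sigma_{(a,t+q)}\Bigr)^s.
\]

We call $e^\sigma_{(b,t)}$ and $e^\sigma_{(b,t+p_b)}$ an \emph{exchange
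pair}. These two solutions take the opposite values $\pm1$ at the site
$(b,t)$. By (S), an exchange pair never lies in a common cone.

\begin{prop}\label{match}
Let $h\in\Z$ and $y\in O_0^+\cap O_h^-$. Write the supports of $y^0$ and
$y^h$ as
\[
U=\{(a,q);\ q\in Q_a\},\qquad V=\{(a,h+q);\ q\in Q'_a\}.
\]
\begin{enumerate}
\item[(i)] The sets $\{e_j^+;\ j\in U\}$ and $\{e_k^-;\ k\in V\}$ are equal.
\item[(ii)] If $Q_a\ne\emptyset$, there are $a'\in I$ and $g\in\Z$ such that
$p_{a'}=p_a$, $Q'_{a'}=Q_a+g$, and $e^+_{(a,u)}=e^-_{(a',u+h+g)}$ for all $u$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply (S) to the cone $O_0^+$. A coordinate at time $h$ which vanishes at $y$
vanishes at each $e_j^+$ with $j\in U$. A coordinate which is negative at $y$
is nonpositive on the whole cone. Hence each $e^+_j$, $j\in U$, is a
nonnegative integral combination of the $e_k^-$, $k\in V$. The same holds
with the roles reversed. Two mutually inverse nonnegative integer matrices
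are permutation matrices, and (i) follows.

Pick $q\in Q_a$. By (i), $e^+_{(a,q)}=e^-_{(a',h+q+g)}$ for some $a'$ and $g$
with $q+g\in Q'_{a'}$. The system is invariant under time shifts, so
$e^+_{(a,u)}=e^-_{(a',u+h+g)}$ for all $u$. If $p_a<p_{a'}$, then the
exchange pair $e^+_{(a,u)}$, $e^+_{(a,u+p_a)}$ lies in a common cone $O_t^-$,
which is impossible. The opposite inequality is excluded in the same way, so
$p_a=p_{a'}$. Call this number $p$.

Let $\tilde q\in Q_a$. Then $|\tilde q-q|<p$, so $-p<\tilde q+g<2p$. The
solution $e^-_{(a',h+\tilde q+g)}=e^+_{(a,\tilde q)}$ lies in $O_h^-$ by (i).
If $\tilde q+g$ were outside $[0,p)$, this solution would form an exchange
pair with a generator of $O_h^-$. Hence $(a',h+\tilde q+g)\in R_h$, and by
(i) this site belongs to $V$. Thus $Q_a+g\subset Q'_{a'}$. The reverse
inclusion follows by symmetry.
\end{proof}

\subsection{The propagation}
Fix $h\in\Z$. Let $\Sigma_h$ be the set of those $a\in I$ for which there is
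$a'\in I$ with
\[
p_{a'}=p_a\qquad\text{and}\qquad
e^+_{(a,u)}=e^-_{(a',u+h)}\ \text{ for all }u.
\]
Such an $a'$ is unique, and the map $a\mapsto a'$ is injective.

\begin{prop}\label{propagate}
For a reversible connected system, $\Sigma_h$ is either empty or equal to
$I$.
\end{prop}

\begin{proof}
Let $b\in\Sigma_h$, and consider the two elements
\[
f_\pm=\sum_{a,q}n^\pm_{ab;q}\,e^+_{(a,q)}\ \in\ O_0^+\cap O_1^+.
\]
Formula \eqref{tropmut} gives
\[
(e^+_{(b,0)})^0+(e^+_{(b,p_b)})^0=(f_-)^0,\qquad
(e^+_{(b,0)})^1+(e^+_{(b,p_b)})^1=(f_+)^1 .
\]
The exchange pair on the left coincides with the exchange pair
$e^-_{(b',h)}$, $e^-_{(b',h+p_{b'})}$. Apply (E) to the latter, with $s=0$
and with $s=1$. We find that each of $f_-$ and $f_+$ equals
\[
\sum_{a,q}n^\varepsilon_{ab';q}\,e^-_{(a,h+q)}\ \in\ O_h^-
\]
for a suitable sign $\varepsilon$. Now apply Proposition \ref{match}(ii) to
$f_\pm$. By reversibility, the sets $Q_a$ and $Q'_{a'}$ are both symmetric
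about $p_a/2=p_{a'}/2$. Hence $g=0$. We conclude that $a\in\Sigma_h$ whenever
some $n^\pm_{ab;q}$ is nonzero.

Suppose that $\Sigma_h$ is a nonempty proper subset of $I$. With respect to
$\Sigma_h$ and its complement, the matrices then have the block form
\[
A_\pm=\begin{pmatrix}*&X_\pm\\0&Z_\pm\end{pmatrix},\qquad
D=\begin{pmatrix}*&0\\0&D'\end{pmatrix}.
\]
The upper right block of \eqref{symp} reads
\[
X_+(z)D'Z_-(z^{-1})^\tr=X_-(z)D'Z_+(z^{-1})^\tr.
\]
Suppose that $X_+$ and $X_-$ are not both zero, and take the highest power of
$z$ occurring in either. Since $Z_\pm(0)=1$, its coefficients in $X_+$ and in
$X_-$ are equal. This contradicts $n^+_{ab;q}n^-_{ab;q}=0$. So $X_\pm=0$, and
the system is not connected.
\end{proof}

\section{The reversible case}\label{sec:rev}

We now prove Theorem \ref{thm2}. A periodic system is simultaneously positive
by Theorem \ref{thm1}. Since $A_\pm(1)=2-N_\pm(1)$, the condition on the
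spectral radii says that $\mu(A_\pm(1))>0$. By Proposition \ref{common} with
$z=1$, this is equivalent to simultaneous positivity. We assume it from now
on, and prove (i)--(iii).

\subsection{One explicit solution}
By reversibility, the matrix
$C(\theta)=\diag(e^{-\ii p_a\theta/2})A_+(e^{\ii\theta})$ is real for real
$\theta$. Its entries are
\[
C(\theta)_{ab}=2\cos(p_a\theta/2)\,\delta_{ab}
-\sum_qn^+_{ab;q}\cos\bigl((q-p_a/2)\theta\bigr).
\]
For $0\le\theta\le\pi/\max p_a$ the cosines in the sum are positive, so
$C(\theta)$ is a $Z$-matrix. We have $\mu(C(0))>0$. At the other end of the
interval some diagonal entry is nonpositive, and hence so is $\mu$. Therefore
$\theta_+$ exists, lies in this interval, and is the first zero of
$\mu(C(\theta))$.

Write $\theta=\theta_+$ and $h=h_+$. So far we know that $h$ is a real number
with $h\ge\max p_a$. Choose a nonzero $w\ge0$ with $C(\theta)w=0$, and let
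$S\subset I$ be its support. Then $A_+(e^{\pm\ii\theta})w=0$.

Let $\psi(s)=\sin\theta s$ for $s\ge0$, and $\psi(s)=0$ for $s\le0$. For real
$s$ put
\[
\kappa_a(s)=w_a\psi(s)+w_a\psi(s-p_a)-\sum_{b,q}n^+_{ab;q}w_b\,\psi(s-q).
\]

\begin{prop}\label{kappa}
We have $\kappa_a(s)>0$ if $a\in S$ and $0<s<p_a$, and $\kappa_a(s)=0$
otherwise.
\end{prop}

\begin{proof}
Vanishing for $s\le0$ is clear. The equation $A_+(e^{-\ii\theta})w=0$ gives,
for all $s$,
\begin{equation}\label{sine}
w_a\sin\theta s+w_a\sin\theta(s-p_a)
=\sum_{b,q}n^+_{ab;q}w_b\sin\theta(s-q),
\end{equation}
and this proves vanishing for $s\ge p_a$. If $a\notin S$, then row $a$ of
$C(\theta)w=0$ shows that all the products $n^+_{ab;q}w_b$ vanish, so that
$\kappa_a=0$.

Let $a\in S$ and $0<s<p_a$. Subtracting \eqref{sine} from the definition of
$\kappa_a$, we get
\[
\kappa_a(s)=w_a\sin\theta(p_a-s)
-\sum_b\sum_{q>s}n^+_{ab;q}w_b\sin\theta(q-s).
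\]
By reversibility this equals $\kappa_a(p_a-s)$. So we may assume that
$s\le p_a/2$. Row $a$ of $C(\theta)w=0$ and reversibility give
\[
w_a\cos(p_a\theta/2)\ \ge\
\sum_b\sum_{q<p_a/2}n^+_{ab;q}w_b\cos\bigl((p_a/2-q)\theta\bigr).
\]
Each cosine on the right is strictly greater than $\cos(p_a\theta/2)\ge0$.
Hence $\sum_b\sum_{q<p_a/2}n^+_{ab;q}w_b\le w_a$. Since
$\theta s\le\pi/2$, we have $\sin\theta(s-q)<\sin\theta s$ for $0<q<s$. It
follows that
\[
\kappa_a(s)=w_a\sin\theta s
-\sum_b\sum_{q<s}n^+_{ab;q}w_b\sin\theta(s-q)>0.\qedhere
\]
\end{proof}

\begin{prop}\label{hump}
Let $0<\tau<1$ with $h-\tau\notin\Z$, and put $t=\lceil h-\tau\rceil$. The
solution with $y^0_{(a,q)}=\kappa_a(q+\tau)$ satisfies
\[
y_a(u)=w_a\sin\theta(u+\tau)\quad(0\le u<t),\qquad
y^t_{(a,u)}=-\kappa_a(u+\tau-h).
\]
In particular $y\in O_0^+\cap O_t^-$. The supports of $y^0$ and $y^t$ consist
of all the sites $(a,u)$ of $R_0$ and $R_t$, respectively, with $a\in S$.
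\end{prop}

\begin{proof}
For every site $j=(a,u)$, the definition of $\kappa_a$ says that
\begin{equation}\label{kappasum}
\kappa_a(u+\tau)=\sum_{b}\sum_{s'\ge0}
\alpha^+_{j,(b,s')}\,w_b\,\psi(s'+\tau).
\end{equation}
We claim that for $0\le s\le t$ and $j=(a,u)\in R_s$,
\begin{equation}\label{partial}
y^s_j=\kappa_a(u+\tau)-\sum_b\sum_{0\le s'<s}
\alpha^+_{j,(b,s')}\,w_b\,\psi(s'+\tau).
\end{equation}
This is true for $s=0$. Suppose it holds for some $s<t$. Taking $u=s$ and
using \eqref{kappasum}, we get $y_a(s)=w_a\psi(s+\tau)$. This number is
nonnegative, because $s+\tau<h$. Then \eqref{tropmut} gives \eqref{partial}
for $s+1$; for the new sites we use $\kappa_a(s+p_a+\tau)=0$. The claim
follows, and with it the formula for $y_a(u)$.

The function $\psi(s'+\tau)+\psi(s'+\tau-h)$ of the integer $s'$ equals
$\psi(s'+\tau)$ for $s'<t$, and vanishes for $s'\ge t$. So for $s=t$ the
double sum in \eqref{partial} equals $\kappa_a(u+\tau)+\kappa_a(u+\tau-h)$.
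This gives the formula for $y^t$. Finally, $0<u+\tau-h<p_a$ for
$(a,u)\in R_t$, and the last statement follows from Proposition \ref{kappa}.
\end{proof}

\subsection{The end of the proof}
Suppose that $h$ is not an integer, and let $n=\lfloor h\rfloor$. By the
choice of $\tau$ we can make $t$ equal to either $n$ or $n+1$. Propositions
\ref{hump} and \ref{match}(i) then show that for $a\in S$ both $e^-_{(a,n)}$
and $e^-_{(a,n+p_a)}$ lie in $O_0^+$. This is impossible for an exchange
pair. So $h$ is an integer, and $t=h$. By inversion the same argument applies
to $h_-$, which proves (i).

Now apply Proposition \ref{match}(ii) to the solution of Proposition
\ref{hump}. For $a\in S$, the sets $Q_a$ and $Q'_{a'}$ are both equal to
$\{0,\dots,p_a-1\}$, so $g=0$. Hence $S\subset\Sigma_h$, and Proposition
\ref{propagate} gives $\Sigma_h=I$. Using inversion once more, we obtain two
permutations $\nu_\pm$ of $I$, preserving the numbers $p_a$, such that
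\begin{equation}\label{nu}
e^+_{(a,u)}=e^-_{(\nu_+(a),u+h_+)},\qquad
e^-_{(a,u)}=e^+_{(\nu_-(a),u+h_-)}.
\end{equation}
In particular $O_0^+=O^-_{h_+}$ and $O_0^+=O^-_{-h_-}$. So the two sequences
in (ii) are reddening.

For $0<s<h_+$ and $a\in S$, the solution of Proposition \ref{hump} has
$y_a(s)>0$ and $y^s_{(a,s-1+p_a)}=-y_a(s-1)<0$. From this and inversion we
get
\begin{equation}\label{minimal}
O_0^\sigma\not\subset O_s^+\quad\text{and}\quad O_0^\sigma\not\subset O_s^-
\qquad\text{for }0<s<h_\sigma,\ \sigma=\pm .
\end{equation}
Thus no shorter forward sequence is reddening. If $O_0^+\subset O^-_{-s}$
with $s>0$, then Proposition \ref{match}(i), applied to an interior point of
$O_0^+$, shows that the two cones are equal. Then $O_0^-=O_s^+$, and
$s\ge h_-$ by \eqref{minimal}. This proves (ii).

Put $H=h_++h_-$ and $\omega=\nu_-\nu_+$. By \eqref{nu} we have
$e^+_{(a,u)}=e^+_{(\omega(a),u+H)}$. So the $C$-matrix leading from time $0$
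to time $H$ is the matrix of the relabeling $(a,q)\mapsto(\omega(a),q+H)$. By
synchronicity, the generic solution of \eqref{ysys}, and hence every
solution, satisfies
\[
Y_{\omega(a)}(u+H)=Y_a(u).
\]
Applying this to the reversed solution $Y_a(-u)$, we get
$Y_{\omega(a)}(u)=Y_a(u+H)$. Together the two identities give
$Y_a(u+2H)=Y_a(u)$ and $Y_{\omega^2(a)}(u)=Y_a(u)$. Since the initial values
are independent, $\omega^2=1$.

Let $\Omega$ be the least period. Then $O_0^+=O_\Omega^+$. On the other hand,
\eqref{minimal} and the equality $O_0^+=O^-_{h_+}$ show that
$O_0^+\ne O_s^+$ for $0<s<H$. So $\Omega\ge H$. Since $\Omega$ divides $2H$,
it equals $H$ or $2H$, and $H$ is a period exactly when $\omega=1$. This
proves (iii), and with it Theorem \ref{thm2}. \qed

\medskip\noindent
Remark: Let us identify $\omega$ for the system \eqref{typeA}. Here $w$ can
be chosen strictly positive. By Proposition \ref{hump} and (S), every
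solution in $O_0^+$ is then nonnegative for $0\le u<h_+$. Take
$y=e^+_{(b,0)}$, and put $F_a(z)=\sum_{0\le u<h_+}y_a(u)z^u$. By
\eqref{tropmut} and \eqref{nu},
\[
\bigl(A_+(z)F(z)\bigr)_a=\delta_{ab}+z^{h_+}\delta_{a,\nu_+(b)}.
\]
For $1\le i_0\le r$ and $1\le s\le r'$, the vector
$m_{(i,i')}=\delta_{ii_0}\sin(\pi si'/h_+)$ is a left null vector of
$A_+(e^{\ii\pi s/h_+})$. Hence $m_{\nu_+(b)}=(-1)^{s+1}m_b$. These vectors
form a basis, so $\nu_+(i,i')=(i,r'+1-i')$. In the same way
$\nu_-(i,i')=(r+1-i,i')$. Thus (iii) becomes
\[
Y_{(r+1-i,\,r'+1-i')}(u+r+r'+2)=Y_{(i,i')}(u),
\]
which is the theorem of \cite{szenes}.

\end{document}
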